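# Sarnak's conjecture for an open and dense set of strictly convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on an open and dense set of smooth strictly convex planar domains the Dirichlet spectrum is locally injective modulo isometries, with a Hölder continuous inverse. No symmetry, analyticity or closeness to a circle is assumed. Every domain in this set is isolated among the smooth domains with the same spectrum, and has no nontrivial isospectral deformation. This confirms a conjecture of P. Sarnak for all strictly convex domains outside a closed nowhere dense set.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded domain with Dirichlet eigenvalues $\lambda_1^2\le\lambda_2^2\le\cdots$. Kac [Ka] asked whether these numbers determine $\Omega$. For domains with corners they do not [GWW], and for smooth domains the question is open (see [CK]). Osgood, Phillips and Sarnak [OPS] proved that isospectral sets of smooth domains are compact, and Sarnak [Sa] conjectured that they are discrete.

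**Sarnak's conjecture.** *Every smooth planar domain has a $C^\infty$-neighborhood in which the only domains with the same spectrum are its isometric copies.*

A weaker property is *spectral rigidity*: every isospectral deformation is trivial. De Simoi, Kaloshin and Wei [DKW] proved rigidity for the length spectrum within the class of axially symmetric domains close to a circle. Hezari and Zelditch [HZ2] deduced the same statement for the Laplace spectrum. These theorems need the symmetry, they need the circle, and they concern deformations only. We remove all three restrictions, at the price of a closed nowhere dense exceptional set.

**Main Result.** *Sarnak's conjecture holds for an open and dense set of smooth strictly convex domains. Near each of them, the shape is a Hölder continuous function of the spectrum.*

### 1.1. Billiard loops and the wave trace

The wave trace $\sum_j\cos t\lambda_j$ is singular only at lengths of closed billiard trajectories and at multiples of the perimeter [AM]. Inverse results usually read these singularities. In [DKW], the orbit of rotation number $1/q$ measures one real component of the $q$-th Fourier coefficient of a deformation, and symmetry says which one. Without symmetry this component cannot be controlled for all $q$ on an open set of domains.

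We work instead at times $t$ where the wave trace is *smooth*. There its derivative with respect to the domain is a Fourier integral operator. This operator samples the deformation at the base points of the non-periodic billiard loops of length $t$.

We show that, after a small change of the domain, *finitely many* families of loops give an elliptic estimate. Since only finitely many families are used, the estimate survives further perturbation. It requires no labelling of orbits, so it applies to any two nearby domains and not only to a deformation.

### 1.2. Related prior results

Zelditch [Ze] proved spectral determination within a generic class of analytic domains with a mirror symmetry. The smooth results concern special domains:

- extremals of the Marvizi–Melrose invariants [MM];
- ellipses [HZ1, HZ2, Ko];
- symmetric deformations near circles and ellipses [DKW, FKS, PT].

To our knowledge, no open set of smooth domains was known on which Sarnak's conjecture, or even spectral rigidity, holds. For negatively curved closed manifolds there are such results: rigidity of surfaces [GK], and local determination by the marked length spectrum [GL]. For the Steklov spectrum, strictly convex isospectral pairs exist arbitrarily near the disk [HST].

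We use several ideas from earlier work.

- The variational formula for the wave trace is from [HZ1], and loop functions are from [MM]; see also [Vi].
- The passage from a linear estimate with loss of derivatives to Hölder stability follows Stefanov and Uhlmann [SU].
- Sums over $1/q$-orbits in Lazutkin coordinates are used as in [ADK, DKW].
- Shaping resonances by $C^\infty$-small perturbations is in the spirit of [KZ], and comparing different resonances at one frequency is in the spirit of [HKS].
- The search for a dominant term in Section 5 is akin to invertibility criteria for weighted shift operators [AL].

### Outline

Section 2 states the theorem, and Section 3 reduces it to a linear estimate. Section 4 describes loops. Section 5 proves the elliptic estimate, and Section 6 removes the remaining finite dimensional kernel. Section 7 lists what is left open. Appendix A treats Lazutkin coordinates, and Appendix B proves a combinatorial lemma.

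## 2. Definitions and statement of results

*Strictly convex* means that the boundary is $C^\infty$ with positive curvature. We identify such a domain with its support function $h(\vartheta)$, where $\vartheta\in\mathbb R/2\pi\mathbb Z$ is the angle of the outer normal. The boundary is
$$\gamma_h=h\,\mathbf e+h'\mathbf e',\qquad \mathbf e=(\cos\vartheta,\sin\vartheta).$$
Its radius of curvature is $\rho=h+h''$ and its length is $\ell=\int h\,d\vartheta$.

The set $\mathcal D=\{h\in C^\infty:\rho>0\}$ is open and convex in $C^\infty$, so it is a Baire space. Let $\operatorname{dist}(h,\tilde h)$ be the infimum of $\|h-g\tilde h\|_{C^2}$ over plane isometries $g$.

**Main Theorem.** *There is an open and dense set $\mathcal O\subset\mathcal D$, invariant under isometries, such that each element of $\mathcal O$ has a neighborhood $U$ and a constant $C$ with*
$$\operatorname{dist}(h,\tilde h)\le C\Big(\sum_{j\ge1}j^{-2}\,|\lambda_j(h)-\lambda_j(\tilde h)|\Big)^{9/10}\qquad\text{for all }h,\tilde h\in U.$$

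**Corollary.** *Let $\Omega\in\mathcal O$.*

*(a) Sarnak's conjecture holds for $\Omega$.*

*(b) Every continuous isospectral family of smooth domains through $\Omega$ consists of isometric domains.*

*(c) If the first $N$ frequencies $\lambda_j$ of two domains near $\Omega$ agree up to $\varepsilon$, then their distance is $O((\varepsilon+N^{-1/2})^{9/10})$.*

*Proof.* Smooth domains near $\Omega$ are strictly convex, which gives (a). In (b), the set of parameters at which the domain is isometric to $\Omega$ is closed, and it is open by (a). Part (c) follows from $\lambda_j\asymp\sqrt j$. ∎

We let $\mathcal O$ be the set of all $h$ that have such a neighborhood. It is open and invariant, so only density needs a proof.

**Notation.** We write $\mathbb T=\mathbb R/\mathbb Z$, and $\|t\|$ is the distance from $t\in\mathbb R$ to $\mathbb Z$. A quantity is $O(q^{-\infty})$ if it is $O(q^{-k})$ for every $k$.

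## 3. A preliminary reduction

Put $w_h(t)=\sum_j\cos t\lambda_j(h)$. The *linearized operator* is
$$T_hn=\partial_\tau w_{h+\tau n}\big|_{\tau=0}.$$
Here $n$ is the normal velocity of the boundary. The kernel of $T_h$ contains the infinitesimal isometries $K_0(h)=\operatorname{span}(\cos,\sin,h')$. This space has dimension three unless $h$ is a disk.

**Lemma 3.1.** *There is $m_0\ge4$ such that for each bounded interval $J$, locally uniformly in $h$ and for small $f$,*
$$\|T_hn\|_{H^{-m_0}(J)}\le C\|n\|_{C^2},\qquad \|(T_{h+f}-T_h)n\|_{H^{-m_0}(J)}\le C\|f\|_{C^2}\|n\|_{C^2},$$
$$\|w_{h+f}-w_h-T_hf\|_{H^{-m_0}(J)}\le C\|f\|_{C^2}^2 .$$

*Proof.* By polarization and Taylor's formula it suffices to bound the first two derivatives of $w_{h+\tau n}$ at $\tau=0$, when $\|n\|_{C^2}=1$.

Extend $n\mathbf e+n'\mathbf e'$ to a vector field $X$ of bounded $C^1$ norm. Pull back the Dirichlet form and the $L^2$ product by $\mathrm{id}+\tau X$. The inverse Laplacian becomes a holomorphic family $G_\tau$ of Hilbert–Schmidt operators on $H^1_0$, defined for $|\tau|<c$.

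For non-real $z$ the function
$$\operatorname{Tr}G_\tau^2(1-zG_\tau)^{-1}=\sum_j\lambda_j^{-2}(\lambda_j^2-z)^{-1}$$
is holomorphic in the disk $|\tau|\le c|\operatorname{Im}z|/(1+|z|^2)$. There it is $O(|z|/|\operatorname{Im}z|)$. By Cauchy's inequalities its derivatives at $\tau=0$ grow at most polynomially in $|z|$ and $|\operatorname{Im}z|^{-1}$.

Now apply the Helffer–Sjöstrand formula to $\zeta\mapsto\zeta\int\varphi(t)\cos(t\sqrt\zeta)\,dt$, cut off below the spectrum, with $\varphi\in C_c^\infty(J)$. Only a fixed number of derivatives of $\varphi$ enters. ∎

**Theorem 3.2.** *Every nonempty open subset of $\mathcal D$ contains a domain $h_1$, not a disk, with the following property. There are a neighborhood $U$ of $h_1$, a bounded interval $J$, integers $s_1>s\ge3$ and a constant $C$ such that*
$$\|n\|_{H^s}\le C\,\|T_hn\|_{H^{-m_0}(J)}^{9/10}\,\|n\|_{H^{s_1}}^{1/10}\tag{3.1}$$
*for all $h\in U$ and all smooth $n$ that are $L^2$-orthogonal to $K_0(h_1)$.*

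*Proof of the Main Theorem.* We show that $h_1\in\mathcal O$. By the implicit function theorem, a small rigid motion takes any domain near $h_1$ into the slice $h_1+K_0(h_1)^\perp$.

Let $h,\tilde h$ lie in this slice and be close to $h_1$, and put $n=\tilde h-h$. Lemma 3.1 and (3.1) give
$$\|n\|_{H^s}\le C\big(\|w_{\tilde h}-w_h\|_{H^{-m_0}(J)}+\|n\|_{H^s}^2\big)^{9/10}.$$
Since $n$ is small, the last term can be absorbed into the left side. Finally, $m_0\ge4$ and $\lambda_j\asymp\sqrt j$ give
$$\|w_{\tilde h}-w_h\|_{H^{-m_0}(J)}\le C\sum_j j^{-2}|\lambda_j(h)-\lambda_j(\tilde h)|.\qquad∎$$

It remains to prove Theorem 3.2.

## 4. Billiard loops

### 4.1. Loops and the linearized operator

A *loop* is a billiard trajectory that starts and ends at the same boundary point, its *base*. The reflection law is not imposed at the base. We identify a loop with its reversal.

The inner vertices of a loop form a critical point of the length of inscribed polygons with the given base. We call the loop *non-degenerate* if this critical point is. It then belongs to a smooth family of loops parametrized by the base. The length $L$ of this family satisfies $L'=0$ exactly at periodic orbits. We call $L'$ the *slope*. A loop is *regular* if it is non-degenerate and has nonzero slope.

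**Lemma 4.1.** *Let $t_0>0$ not be a multiple of $\ell$, and suppose that all loops of length $t_0$ are regular. Then there are finitely many of them. Let $\vartheta_i(t)$ be the bases of their continuations of length $t$. Near $t_0$,*
$$T_hn=\sum_i\mathcal A_i(n\circ\vartheta_i)+\mathcal Sn,$$
*where the $\mathcal A_i$ are elliptic classical pseudodifferential operators of order $3/2$, and $\mathcal S$ is smoothing. The principal symbols depend continuously on $h$.*

*Proof.* Let $S^b(t;y,y')$ be the kernel of $\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$, differentiated normally in both variables and restricted to the boundary. By [HZ1, Lemma 1],
$$T_hn(t)=\frac t2\int S^b(t;y,y)\,n(y)\,ds(y).$$

We use two standard facts; see [AM, MS, Ch, GM] and the proof of [HZ1, Theorem 2].

- For $t>0$, the wave front set of $S^b$ lies over the billiard trajectories and gliding rays of length $t$ from $y$ to $y'$.
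- Near a non-degenerate transversal trajectory of length $L(y,y')$, the kernel has the form $\int e^{i\xi(t-L(y,y'))}b(y,y',\xi)\,d\xi$. Here $b$ is an elliptic classical symbol of order $3/2$, whose principal part is given by geometrical optics.

Gliding rays return to their base only at multiples of $\ell$, and loops with small angles have lengths near such multiples. So the loops of length $t_0$ form a compact set, which is finite by regularity.

Set $y'=y$. A loop and its reversal contribute equally, because $S^b$ is symmetric. The substitution $t'=L(y,y)$ turns each contribution into $\mathcal A_i(n\circ\vartheta_i)$. ∎

### 4.2. Loops near the boundary

The Lazutkin coordinate $x\in\mathbb T$ and weight $\mu$ are
$$x(\vartheta)=\Lambda^{-1}\int_0^\vartheta\rho^{1/3},\qquad \Lambda=\int_0^{2\pi}\rho^{1/3},\qquad\mu=\tfrac12\Lambda\rho^{-1/3}.$$
Through this coordinate we regard functions of $\vartheta$ as functions of $x$.

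We recall the following from [La, MM]. There is $q_0$ such that for $q\ge q_0$ each boundary point is the base of exactly one loop with $q$ sides and winding number one. We call it the *$q$-loop*. It is non-degenerate, and its length is
$$L_q=\ell-\Lambda^3/(24q^2)+O(q^{-4}).\tag{4.1}$$
All other loops of length at most $3\ell/2$ have boundedly many sides and angles bounded below. We call these loops *coarse*. All bounds here are locally uniform in a fixed $C^k$ norm.

The next lemma is proved in Appendix A.

**Lemma 4.2.** *There is a smooth family of circle diffeomorphisms*
$$u(\theta,\sigma)=\theta+\sigma\alpha(\theta)+O(\sigma^2),$$
*depending smoothly on parameters in $h$, where $\alpha$ has mean zero and*
$$a:=\alpha'=\frac{\Lambda^2}{120}\,(4\partial_\vartheta^2+1)\rho^{-2/3}+\mathrm{const}.\tag{4.2}$$
*Put $u_q=u(\cdot,q^{-2})$. Let $\delta_q(\theta)$ be half the exterior angle at $u_q(\theta)$ of the polygon with vertices $x=u_q(\theta+k/q)$. Then $q\sin\delta_q$ is a smooth function of $(\theta,q^{-2})$, equal to $\mu+O(q^{-2})$.*

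*Define*
$$P_qf(\theta)=2\sum_{k=0}^{q-1}f\big(u_q(\theta+k/q)\big)\sin\delta_q(\theta+k/q).$$
*There is an absolute constant $C_0$ with the following property. If $q$ is large and $\|f\|_{C^4}\le q^{-C_0}$, then the $q$-loop of $h+f$ based at $u_q(\theta)$ has length*
$$\ell_q+P_qf(\theta)+O\big(q^{C_0}\|f\|_{C^4}^2+q^{-\infty}\big),\tag{4.3}$$
*where $\ell_q$ does not depend on $\theta$ or $f$. The error bound also holds for first derivatives in $\theta$ and in parameters of $h$. The vertices and angles of the loop differ from those of the polygon by $O(q^{C_0}\|f\|_{C^4}+q^{-\infty})$.*

### 4.3. Generic conditions

Call two distinct points $y,y'\in\mathbb T$ a *resonant pair* if $a(y)=a(y')$ and $y-y'$ is rational.

**Lemma 4.3.** *The following hold on a residual subset of $\mathcal D$.*

*(G1) Every loop of length $\ell$ is regular.*

*(G2) The function $a$ is Morse with distinct critical values. There are at most countably many resonant pairs. No level set of $a$ contains two of them, and no critical level contains one.*

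*(G3) The Fourier coefficients satisfy $\hat\alpha(l)\ne0$ for $|l|\ge2$. If the variation of $a$ at fixed $x$ in the direction $n$ is a trigonometric polynomial of degree at most one, then $n\in\operatorname{span}(h,\cos,\sin)$.*

*Proof.* (G1). Fix a combinatorial type of loop with $p$ distinct vertices, each of which may be visited several times. The 2-jets of $h$ at $p$ distinct angles, together with $\ell$, depend submersively on $h$. As coordinates take the positions, normals and curvatures at the vertices, and $\ell$.

For a loop of length $\ell$, the positions determine $\ell$ and the normals at the $p-1$ vertices other than the base. Periodicity also determines the normal at the base. Degeneracy is a polynomial equation in the curvatures. It is nontrivial, because the Hessian is negative definite when all curvatures are large.

So the non-regular loops of length $\ell$ form a semialgebraic set of codimension at least $p+1$. The $p$ angles range over a $p$-dimensional space, so a generic $h$ avoids this set by the transversality theorem.

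(G2). Let $A=(4\partial_\vartheta^2+1)\rho^{-2/3}$. The variations of $x,A,A',A''$ at an angle $\vartheta_i$ have leading terms that are nonzero multiples of $n',n^{(4)},n^{(5)},n^{(6)}$ at $\vartheta_i$. Hence, at finitely many distinct angles, the differences of $x$ and the values of $A,A',A''$ can be varied independently.

For prescribed rational differences, a resonant pair imposes two equations on two angles. Each configuration excluded in (G2) imposes more equations than it has angles. Transversality applies again.

(G3). At the unit disk the variation of $a$ is
$$-\tfrac{\pi^2}{45}(4\partial_\vartheta^2+1)(\partial_\vartheta^2+1)n+\mathrm{const}.$$
So for $|l|\ge2$ the coefficient $\hat\alpha(l)$ does not vanish identically on $\mathcal D$. It is analytic along segments, so it is nonzero on an open dense set.

Now restrict $n$ to the orthogonal complement of $1,\cos,\sin$ in $H^4$. Consider the map sending $(n,c_0,c_1,c_2)$ to the variation of $a$ plus $c_0+c_1\cos2\pi x+c_2\sin2\pi x$, regarded as an $L^2$ function of $\vartheta$. This map is Fredholm of index zero, analytic along segments in $\mathcal D$, and invertible at the disk. It is therefore invertible on an open dense set.

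On that set the directions $n$ in (G3) form a space of dimension at most three. This space contains $h,\cos,\sin$, because dilations and translations do not change $a$. ∎

Assume (G2). Call $x_0\in\mathbb T$ *admissible* if $x_0-y$ is irrational whenever the level of $y$ is critical or contains a resonant pair. All but countably many points are admissible. For admissible $x_0$ and $c\ne a(x_0)$, we have:

> (4.4) The set $Z_c=a^{-1}(c)\cup\{x_0\}$ contains at most one pair with rational difference. It contains none if $c$ is a critical value.

## 5. An elliptic estimate on open sets of domains

**Proposition 5.1.** *Every nonempty open subset of $\mathcal D$ contains a nonempty open set $\mathcal V$, containing no disk, with the following property. There are a finite union $I$ of bounded open intervals and an integer $s_0\ge3$ such that, for $h\in\mathcal V$, $s\ge s_0$ and smooth $n$,*
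$$\|n\|_{H^s}\le C\big(\|T_hn\|_{H^s(I)}+\|n\|_{L^2}\big),\tag{$E_s$}$$
$$\|T_hn\|_{H^s(I)}\le C\|n\|_{H^{s+2}}.\tag{$B_s$}$$
*The constant may depend on $h$ and $s$.*

Fix $h_0$ in the given open set satisfying (G1) and (G2). In this section $x,a,\mu,u_q,P_q$ always refer to $h_0$. Put
$$f_q=\log u_q'\circ u_q^{-1},\qquad O_q(x)=\{u_q(u_q^{-1}(x)+k/q):1\le k<q\}.$$
Then $f_q(x)=F(x,q^{-2})$, where $F$ is smooth and $F=\sigma a+O(\sigma^2)$.

If we differentiate the formula of Lemma 4.1 $s$ times, each base point acquires the weight $|L'|^{-s}$. Along a $1/q$-orbit these weights will be proportional to $e^{sf_q}$. If the sum is small, then no term can dominate the others. The next lemma says that some term must dominate.

For a continuous function $\psi:\mathbb T\to[-\infty,0]$ with maximum $0$, put
$$m(q)=\max(\psi+f_q),\qquad M_q=\{\psi+f_q\ge m(q)-q^{-7}\}.$$
Let $q<q'$, $y\in M_q$ and $z\in M_{q'}$. Adding the two defining inequalities gives
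$$(f_q-f_{q'})(z)\le(f_q-f_{q'})(y)+2q^{-7}.$$
Dividing by $q^{-2}-q'^{-2}\ge q^{-3}$, we get
$$a(z)\le a(y)+Cq^{-2}|y-z|+Cq^{-4}.\tag{5.1}$$

**Lemma 5.2.** *Let $x_0$ be admissible and $\delta_0>0$. There are $\eta>0$ and $R\ge2$ such that, for large $Q$, no $\psi$ as above has both of the following properties for all integers $q\in[Q,Q^R]$.*

*(i) $|a-a(x_0)|\ge\delta_0$ on $M_q$.*

*(ii) If $\psi(x)\ge-1$ and $\|q(x-x_0)\|\ge\eta$, then some $y$ within $q^{-2}$ of $O_q(x)$ satisfies*
$$\psi(y)+f_q(y)\ge\psi(x)+f_q(x)-q^{-7}.$$

The proof is in Appendix B.

*Proof of Proposition 5.1.*

**Step 1: two sawtooth perturbations.** Choose admissible points $x_1,x_2$ with $a(x_2)-a(x_1)=3\delta_0>0$. Take $\eta$ and $R$ that work in Lemma 5.2 for both. Set
$$\mathcal Q_1=[Q,Q^R],\quad\mathcal Q_2=[Q^{3R},Q^{3R^2}],\quad \varpi_1=Q^{-R-1},\quad\varpi_2=Q^{-3R^2-1}.$$

Let $\beta$ be a smooth function of integral one, positive on $(-1,1)$ and zero elsewhere. Let $\Sigma_i$ be the function of mean zero on $\mathbb T$ with
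$$\Sigma_i'=1-\varpi_i^{-1}\beta\big((x-x_i)/\varpi_i\big).$$
Put
$$h=h_0+A_1\Sigma_1/\mu+A_2\Sigma_2/\mu,\qquad A_1=Q^{-2D},\quad A_2=Q^{-3D}.$$
We first take $D$ large, depending on $R$ and on the given open set, and then $Q$ large. Then $h$ lies in that open set.

For $q\in\mathcal Q_i$ we claim that, in $C^1$,
$$L_q(u_q(\theta))=\mathrm{const}+A_i\big(W_q(\theta)+O(q^{-20})\big),\qquad W_q=P_q(\Sigma_i/\mu).\tag{5.2}$$
We apply (4.3). The quadratic error is negligible because $A_1^2=Q^{-D}A_2$.

- On $\mathcal Q_1$ the second sawtooth is negligible because $A_2=Q^{-D}A_1$.
- On $\mathcal Q_2$ the first sawtooth contributes a constant up to $O(q^{-\infty})$. Indeed, $P_q$ retains only frequencies divisible by $q$, while the $k$-th derivative of $\Sigma_1$ is $O(q^{k/2})$.

The function $W_q$ has period $1/q$. In each period, outside one interval of length about $2\varpi_i$, it satisfies $W_q'=2+O(q^{-2})$ and $W_q''=O(1)$. On that interval it drops by about $2/q$, with the profile of $\int\beta$.

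Let $\|q(x-x_i)\|\ge\eta/2$. The value $L_q(x)$ is attained during a drop only where the primitive of $\beta$ lies in $[\eta/4,1-\eta/4]$. There $|W_q'|\ge cQ$, since $q\varpi_i\le1/Q$. So, apart from the $q$-loop at $x$, the loops of length $L_q(x)$ are of three kinds.

1. There are $q-1$ further $q$-loops with bases $y$ within $q^{-10}$ of $O_q(x)$. By (5.2) and periodicity,
$$\log|L_q'(y)|+f_q(y)=\log|L_q'(x)|+f_q(x)+O(q^{-10}).\tag{5.3}$$
2. There are $q$-loops based in the drops. Their slopes exceed $100|L_q'(x)|$ in modulus.
3. There may be coarse loops. By (G1) and compactness they are regular, with slopes bounded below independently of $Q$. These slopes also exceed $100|L_q'(x)|$.

By (4.1), no $q'$-loop with $q'\ne q$ has this length.

Let $I$ be the union, over $i=1,2$ and $q\in\mathcal Q_i$, of the sets $L_q(\{\|q(x-x_i)\|>\eta/2\})$. Only finitely many $q$ occur. So there is a neighborhood $\mathcal V$ of $h$ on which the following remain true:

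- all loops with length in $\bar I$ are regular;
- the description 1–3 holds whenever $\|q(x-x_i)\|\ge\eta$;
- the corresponding lengths lie in a compact subset of $I$.

Lemma 4.1 now gives $(B_s)$. A disk has constant $L_q$, so $\mathcal V$ contains no disk.

**Step 2: a pointwise relation.** Fix a domain in $\mathcal V$ and a real function $n$. Put
$$g(x)=\sum_{j>0}(2\pi j)^s\hat n(j)e^{2\pi ijx},\qquad \mathcal E=\|T_hn\|_{H^s(I)}+\|n\|_{H^{s-1/4}}.$$
Cut off $T_hn$ inside $I$ and apply the Fourier multiplier $\xi_+^{s-3/2}$. Operators of order $s-1$ map $H^{s-1/4}$ into $C^0$. So Lemma 4.1 gives, for $t$ in the compact set above,
$$\Big|\sum_\iota c_\iota\,|L_\iota'|^{-s}\,g^\pm(y_\iota)\Big|\le C_s\mathcal E .\tag{5.4}$$
The sum runs over the loops of length $t$, with bases $y_\iota$ and slopes $L_\iota'$. The function $g^\pm$ is $g$ or $\bar g$, according to the sign of the slope. The number of terms is bounded, and the $|c_\iota|$ are bounded above and below. These bounds are uniform on $\mathcal V$, after shrinking it, and *independent of $s$*.

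**Step 3: conclusion.** Normalize $\max|g|=1$ and put $\psi=s^{-1}\log|g|$. Suppose that $\mathcal E$ is sufficiently small in terms of $s$ and the domain.

Let $q\in\mathcal Q_i$, $\|q(x-x_i)\|\ge\eta$ and $\psi(x)\ge-1$. Take $t=L_q(x)$ in (5.4) and multiply by $|L_q'(x)|^s$. The term of $x$ has size at least $ce^{-s}$. The terms of kinds 2 and 3, and the right side, are $O(100^{-s})$.

For large $s$, some term of kind 1 must therefore be comparable to the term of $x$. By (5.3), its base $y$ satisfies
$$\psi(y)+f_q(y)\ge\psi(x)+f_q(x)-C/s-O(q^{-10}).$$
So for $s\ge s_0$, property (ii) of Lemma 5.2 holds on $\mathcal Q_i$ with $x_0=x_i$, for both $i$.

If $a\ge a(x_1)+\delta_0$ on $M_q$ for all $q\in\mathcal Q_1$, then (i) holds on $\mathcal Q_1$. Otherwise (5.1) gives $a\le a(x_2)-\delta_0$ on $M_q$ for all $q\in\mathcal Q_2$, and (i) holds on $\mathcal Q_2$. Both cases contradict Lemma 5.2.

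Hence $\max|g|\le C\mathcal E$. Since $\|n\|_{H^s}\le C(\max|g|+\|n\|_{L^2})$, interpolation gives $(E_s)$. ∎

## 6. Proof of Theorem 3.2

### 6.1. Uniform estimates

Take $\mathcal V$ from Proposition 5.1. The set of $h\in\mathcal V$ for which $(E_s)$ and $(B_{s+1})$ hold with a given constant is closed in $\mathcal V$. Indeed, along a convergent sequence in this set, $T_hn$ converges as a distribution by Lemma 3.1. It is bounded in $H^{s+1}(I)$, so it converges in $H^s(I)$.

By Baire's theorem there is a residual set $\mathcal R\subset\mathcal V$ such that, for each $h\in\mathcal R$ and each large $s$, both estimates hold with a uniform constant near $h$.

Let $K(h)$ be the space of smooth $n$ with $T_hn=0$ on all of $\mathbb R$. By $(E_s)$ and $(B_s)$, the kernel of $T_h$ in $H^{s+2}$ is finite dimensional. These kernels decrease with $s$, so they equal $K(h)$ for large $s$.

Choose $h_1\in\mathcal R$ with $\dim K(h_1)$ minimal. Choose a large $s$ such that the kernel of $T_{h_1}$ in $H^s$ is $K(h_1)$. There are a neighborhood $U$ of $h_1$ and a bounded interval $J\supset I$ such that
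$$\|n\|_{H^s}\le C\big(\|T_hn\|_{H^s(I)}+\|T_hn\|_{H^{-m_0}(J)}\big)\qquad\text{for }h\in U,\ n\perp K(h_1).\tag{6.1}$$

If not, there are domains $h^{(k)}\to h_1$ and functions $n_k\perp K(h_1)$ with $\|n_k\|_{H^s}=1$, for which the right side with $J=(-k,k)$ tends to zero. By Lemma 3.1, any $C^2$ limit of the $n_k$ lies in $K(h_1)$, so it vanishes. This contradicts the uniform estimate $(E_s)$.

Put $s_1=10s+9m_0+2$. Shrink $U$ to a $C^{k_0}$-ball about $h_1$, with $k_0$ large, on which $(B_{s_1-2})$ and $(E_{s_1})$ are uniform. Interpolating between $H^{-m_0}(I)$ and $H^{s_1-2}(I)$ in (6.1) gives (3.1) for all $n\perp K(h_1)$. *It remains to prove that $\dim K(h_1)=3$.*

By (6.1), the orthogonal projection $K(h)\to K(h_1)$ is injective for $h\in U$. By minimality it is bijective for $h\in U\cap\mathcal R$. Fix an element of $K(h_1)$, and let $n_h\in K(h)$ be its preimage.

By (6.1) and $(E_{s_1})$, the functions $n_h$ are bounded in $H^{s_1}$. Apply (3.1) to $n_h-n_{\tilde h}$ and use Lemma 3.1. This gives
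$$\|n_h-n_{\tilde h}\|_{H^s}\le C\|h-\tilde h\|_{C^2}^{9/10}.\tag{6.2}$$
We extend $h\mapsto n_h$ to all of $U$ by continuity.

### 6.2. Almost periodic loops

For an inscribed polygon let $\vartheta_k$ be its vertices and $\delta_k$ half its exterior angles.

**Lemma 6.1.** *There is an absolute constant $C$ with the following property. Let $h$ lie in the ball concentric with $U$ of half the radius, and let $q$ be large. If a $q$-loop of $h$ has slope $|L_q'|\le q^{-k_0-C}$, then*
$$\Big|\sum_kn_h(\vartheta_k)\sin\delta_k\Big|\le q^C|L_q'|^{9/10}.$$

*Proof.* We first show that the sum vanishes for a periodic $q$-loop of any domain in $U$. We use two known results.

- For a residual set of domains, all periodic orbits are non-degenerate and distinct primitive orbits have rationally independent lengths [PS, Theorems 6.2.3 and 6.4.1].
- For such a domain, the leading singularity of $T_hn$ at the length of the orbit is a nonzero multiple of $\sum n(\vartheta_k)\sin\delta_k$ [HZ1, Theorem 2].

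A small change of the curvatures at the vertices makes the given orbit non-degenerate. It then persists in nearby domains that belong both to this residual set and to $\mathcal R$. For those domains the sum vanishes, and (6.2) lets us pass to the limit.

Now take a loop of small slope. Its two angles at the base differ by $O(q|L_q'|)$. Change $h$ on an interval of length $c/q$, keeping the base point on the boundary and making the bisector normal there. The same polygon is then periodic.

The change has $C^k$ norm $O(q^{k+1}|L_q'|)$ for each $k$, so the new domain lies in $U$. Now apply (6.2). ∎

### 6.3. Removing the kernel

Fix $C_1$ large in terms of $k_0$, and put $s_2=2C_1+1$. Inside the smaller ball of Lemma 6.1, choose a $C^{k_1}$-ball $U'$ on which $(E_{s_2})$ is uniform. Then $n_h$ is bounded in $H^{s_2}$ on $U'$.

Choose $h_*\in U'\cap\mathcal R$ satisfying (G3). We shall prove that $K(h_*)=K_0(h_*)$. This gives $\dim K(h_1)=3$.

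Any element of $K(h_*)$ has the form $n_*=n_{h_*}$. From now on the objects of Section 4.2 refer to $h_*$. A dot denotes their derivative at $\tau=0$ along $h_*+\tau n_*$. When we differentiate $P_qf$, we keep $f$ fixed as a function of $\vartheta$.

**Step 1: two harmonics.** We have
$$P_qf=2\sum_mb_{q,m}(f)e^{2\pi imq\theta},\qquad b_{q,m}(f)=\int f(u_q(\theta))\,q\sin\delta_q(\theta)\,e^{-2\pi imq\theta}d\theta .$$
The last formula also makes sense for large non-integer $q$.

For $m=1,2$ let $B_mf$ be the real function whose $j$-th Fourier coefficient is $b_{j/m,m}(f)$ for large $j>0$, the finitely many remaining coefficients being zero. Substitute $x=u_q(\theta)$. We find that $B_m$ is multiplication by $\mu$, followed by a classical pseudodifferential operator with symbol
$$1+2\pi im^2\alpha(x)/j+O(j^{-2}).$$
So, modulo smoothing operators that depend smoothly on $\tau$,
$$B_2=\mathsf GB_1,\qquad\mathsf G\text{ has symbol }1+6\pi i\,\alpha(x)/j+O(j^{-2}).\tag{6.3}$$

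**Step 2: a test perturbation.** Fix an integer $d\ge1$ and $z\in\mathbb C$. For large $N$ put
$$p=e^{2\pi iNx}+ze^{2\pi i(N+d)x}.$$
Let $v$ be obtained by applying a parametrix of $B_1$ to $2\operatorname{Re}p$. Then $B_1v=2\operatorname{Re}p+O(N^{-\infty})$. Also $v=\operatorname{Re}(e^{2\pi iNx}v_N)$, with $v_N$ bounded in $C^\infty$.

Let $q\ge N/3$ and $m\ge1$. By non-stationary phase, $b_{q,m}(v)$ and $\dot b_{q,m}(v)$ are $O((mq)^{-\infty})$ unless $0.9N<mq<1.1N$.

Fix $D>k_1+2C_1$ and put
$$\varepsilon=N^{-D},\qquad h=h_*+\varepsilon v,\qquad r=n_h-n_*,\qquad q_{\max}=\varepsilon^{-1/C_1}.$$
Then $h\in U'$ for large $N$. We consider only $N/3\le q\le q_{\max}$. By the choice of $C_1$, the powers of $q$ and $N$ lost in Lemmas 4.2 and 6.1 are at most $\varepsilon^{-1/100}$. By (6.2), $\|r\|_{H^s}\le\varepsilon^{0.89}$. Moreover $r$ is bounded in $H^{s_2}$.

Call $\theta$ *$q$-critical* if $|(P_qv)'(\theta)|\le\varepsilon$. By (4.3), the $q$-loop of $h$ at such a point has slope at most $\varepsilon^{1.98}$. So Lemma 6.1 gives
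$$\Big|\sum_k(n_*+r)(\vartheta_k)\sin\delta_k\Big|\le\varepsilon^{1.77}.$$

We compute twice this sum in two parts.

- By Lemma 4.2, the part coming from $r$ is $P_qr(\theta)+O(\varepsilon^{1.8})$.
- The part coming from $n_*$ is the $\tau$-derivative of the length of the loop, up to a bounded multiple of the slope. By (4.3) it equals $\dot\ell_q+\varepsilon\dot P_qv(\theta)+O(\varepsilon^{1.8})$.

Therefore the function $E_q=P_qr+\varepsilon\dot P_qv$ satisfies
$$|E_q(\theta)+\dot\ell_q|\le\varepsilon^{1.7}\quad\text{at every $q$-critical }\theta.\tag{6.4}$$

**Step 3: first harmonics.** Put $Y=B_1r+\varepsilon\dot B_1v$. If $0.9N\le q\le q_{\max}$ and $q\ne N,N+d$, then every $\theta$ is $q$-critical. So (6.4) gives $|\hat Y(q)|\le\varepsilon^{1.7}$.

The $H^{s_2}$ bound shows that the Fourier coefficients of $B_1r$ beyond $q_{\max}$ have absolute sum $O(\varepsilon^2)$. Hence those beyond $1.1N$ have absolute sum $O(\varepsilon^{1.6})$. Since $B_1$ is elliptic, the part of $\mu r$ with frequencies above $1.2N$ is uniformly $O(\varepsilon^{1.6})$.

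The remaining part of $\mu r$ contributes $O((mq)^{-\infty})$ to $b_{q,m}$ when $mq\ge1.4N$. It follows that the part of $E_q$ with frequencies at least $1.4N$ is uniformly $O(\varepsilon^{1.5})$.

For $q=N$ and $q=N+d$, only the first harmonic of $E_q$ then remains. Compare (6.4) at the maximum and at the minimum of the first harmonic of $P_qv$. We obtain real numbers $\beta_0,\beta_1$ such that
$$\hat Y(N)=i\varepsilon\beta_0+O(\varepsilon^{1.5}),\qquad\hat Y(N+d)=i\varepsilon\beta_1z+O(\varepsilon^{1.5}).\tag{6.5}$$
If $z=0$, the second formula holds because every $\theta$ is $(N+d)$-critical.

**Step 4: second harmonics.** Fix an integer $l$ with $|l|\ge2$ and $|l-d|\ge2$. Take $N\equiv l\pmod2$ and $q=(N+l)/2$. Put
$$X_l=\hat\alpha(l)+z\hat\alpha(l-d),$$
and suppose that $X_l\ne0$. Up to $O(N^{-\infty})$, the function $P_qv$ consists of a single second harmonic. By (6.3) its coefficient is twice
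$$W=\widehat{\mathsf Gp}(N+l)=\frac{6\pi i}N\big(X_l+O(1/N)\big).$$

In each period this harmonic has four equally spaced critical points. Take the alternating sum of (6.4) over them. This removes the constant and the first harmonic of $E_q$. It leaves
$$\operatorname{Re}(\overline W\Theta)=O(\varepsilon^{1.5}|W|),$$
where $\Theta$ is the $(N+l)$-th Fourier coefficient of $B_2r+\varepsilon\dot B_2v$.

By (6.3), this function equals $\mathsf GY+\varepsilon\dot{\mathsf G}B_1v$, up to terms whose $(N+l)$-th coefficient is $O(N^{-\infty})$. Insert Step 3. The contribution $i\varepsilon\beta_0W$ to $\Theta$ drops out of the real part. With $\beta_N=\beta_1-\beta_0$, we get
$$\operatorname{Re}\Big[\overline{X_l}\,\big(\dot X_l+i\beta_Nz\,\hat\alpha(l-d)\big)\Big]=O\Big(\frac{1+|\beta_N|}N\Big).\tag{6.6}$$
The number $\beta_N$ does not depend on $l$. It is absent when $z=0$, and then the condition on $l-d$ is not needed.

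**Step 5: conclusion.** Take $z=0$ and let $N\to\infty$. We find that $\partial_\tau\hat\alpha(l)=i\chi_l\hat\alpha(l)$ for $|l|\ge2$, with real numbers $\chi_l=-\chi_{-l}$.

For general $z$, the left side of (6.6) now equals
$$(\chi_l-\chi_{l-d}-\beta_N)\,\operatorname{Im}\big(\overline{\hat\alpha(l)}\,z\,\hat\alpha(l-d)\big).$$
Given two allowed indices of the same parity, choose $z$ so that the last factor is nonzero for both. This is possible by (G3). Then $\beta_N$ is bounded, and $\chi_l-\chi_{l-d}$ takes the same value at the two indices.

For $d=1$, using also $\chi_{-3}-\chi_{-4}=\chi_4-\chi_3$, we get $\chi_l=\chi_2+(l-2)c$ for $l\ge2$ and some $c$. For $d=5$ and $l=3,7$, we get $\chi_3+\chi_2=\chi_7-\chi_2$, that is, $\chi_2=2c$. So $\chi_l=cl$ for $|l|\ge2$.

Thus $\dot a$ is a multiple of $a'$ plus a trigonometric polynomial of degree at most one. The rotation direction $h_*'$ changes $a$ by a nonzero multiple of $a'$. By (G3),
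$$n_*\in\operatorname{span}(h_*,h_*',\cos,\sin).$$
Dilations change the spectrum, so $h_*\notin K(h_*)$. Hence $K(h_*)=K_0(h_*)$, and Theorem 3.2 follows. ∎

## 7. Concluding remarks

*The exceptional set.* We do not prove Sarnak's conjecture for every strictly convex domain, and the proof does not exhibit an explicit element of $\mathcal O$. Some exceptions are unavoidable for this method. At a mirror-symmetric domain, $T_h$ annihilates every odd function.

*Global determination.* The theorem is local, as is the conjecture. It does not exclude an isospectral domain far from the given one.

*The length spectrum.* Non-periodic loops are seen by the wave trace but not by the length spectrum. Rigidity for the length spectrum on an open set of non-symmetric convex domains does not follow from our argument.

## Appendix A. Lazutkin coordinates

We prove Lemma 4.2, following [La] and [DKW, Appendix A].

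Consider an arc of length $\Delta$. Let $\kappa,\kappa',\kappa''$ be the curvature and its arc-length derivatives at the midpoint. The chord has length
$$\Delta-\frac{\kappa^2}{24}\Delta^3+\Big(\frac{\kappa^4}{1920}-\frac{\kappa'^2}{1440}-\frac{\kappa\kappa''}{480}\Big)\Delta^5+O(\Delta^7).$$
In the Lazutkin coordinate, the chord from $x$ to $x'$ has length $\Delta-\frac{\Lambda^3}{24}\Phi(x,x')$. The function $\Phi$ is smooth and antisymmetric near the diagonal. With $\xi=x'-x$,
$$\Phi=\xi^3+c\Big(\frac{x+x'}2\Big)\xi^5+O(\xi^7),\qquad c=-\frac{\Lambda^2}{80}(4\partial_\vartheta^2+1)\rho^{-2/3}.$$

We seek a formal solution $u=\theta+\sum_{j\ge1}\omega^{2j}\alpha_j(\theta)$ of
$$\partial_2\Phi\big(u(\theta-\omega),u(\theta)\big)+\partial_1\Phi\big(u(\theta),u(\theta+\omega)\big)=0 .$$
The left side is odd in $\omega$. Its coefficient of $\omega^{2j+3}$ is $-6\alpha_j''$ plus terms determined at earlier orders. The product of the left side with $\partial_\theta u$ always has mean zero. So these equations can be solved successively, with each $\alpha_j$ of mean zero.

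The first equation is $6\alpha_1''+4c'=0$, which gives (4.2). Borel's lemma produces $u(\theta,\sigma)$ with $\sigma=\omega^2$, smoothly in parameters. The half exterior angle is smooth and odd in $\omega$, with leading term $\mu\omega$.

The polygon with vertices $u_q(\theta+k/q)$ is therefore a critical point of the length up to $O(q^{-\infty})$. Its length is a constant $\ell_q$ up to the same error.

Differentiating in $\theta$ shows that the Hessian of the length annihilates the positive vector $\xi_k=u_q'(\theta+k/q)$, up to $O(q^{-\infty})$. The off-diagonal entries of the Hessian are positive and comparable to $1/q$. So on vectors $(\xi_k\zeta_k)$ the Hessian equals
$$-\sum_kb_k(\zeta_{k+1}-\zeta_k)^2,\qquad b_k\asymp1/q,$$
up to $O(q^{-\infty})$. With the base fixed, its inverse has norm $O(q^3)$.

The boundary of $h+f$ is $\gamma_h+f\mathbf e+f'\mathbf e'$. The length function therefore has derivatives bounded by fixed powers of $q$, and its first variation in $f$ at the polygon is $P_qf+O(q^{-\infty})$. The quantitative implicit function theorem and Taylor's formula give the remaining assertions. ∎

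## Appendix B. Proof of Lemma 5.2

Suppose that $\psi$ satisfies (i) and (ii). Call the point $y$ in (ii) a *partner* of $x$. It satisfies
$$y=x+j/q+O(q^{-2}),\qquad j\not\equiv0\pmod q.$$
A partner of a maximizer of $\psi+f_q$ lies in $M_q$. All $o(1)$ terms refer to $Q\to\infty$.

**Step 1: constants.** Let $c$ be a value of $a$ with $|c-a(x_0)|\ge\delta_0$. We choose a small $\eta>0$, a large integer $N_0$, and small disjoint intervals $U_z$ about the points $z\in Z_c$, with the following property.

> (A) Pick one point in each $U_z$, or two if $z$ is a critical point. Among any $N_0$ consecutive integers there is a $q$ with $\|q(y-y')\|>2\eta$ for all picked points $y,y'$ lying in different intervals.

To see that this is possible, fix a difference $d$ of two points of $Z_c$. Consider the proportion of $j\in[0,N_0)$ with $\|\phi+jd\|\le3\eta$. For small $\eta$ and large $N_0$, uniformly in $\phi$, it is at most $7\eta$ if $d$ is irrational, and at most $2/3$ if $d$ is rational. By (4.4) the sum of these proportions is less than one. So intervals shorter than $\eta/(2N_0)$ will do.

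Next choose $\eta'\le\eta/8$ such that $|y-y'|\le\frac{\eta}{8\eta'}|a(y)-a(y')|$ on each interval about a regular point of $a^{-1}(c)$. Shrink the intervals so that $N_0|U_z|\le\eta'/100$. Let $V_c$ be an open interval about $c$ whose preimage under $a$ lies in their union.

Finitely many $V_c$ cover the allowed levels, and in the lemma we take the least of their $\eta$'s. By (5.1), the levels $a(M_q)$ decrease with $q$, up to errors $O(q^{-2})$. So if $R$ is large, there is a range $[P,P^{110}]\subset[Q,Q^R]$ on which all $a(M_q)$ lie in a single $V_c$. We work in this range from now on.

**Step 2: slow blocks.** If $c$ is a critical value, let $z_0$ be the critical point and $U_0$ its interval. For $y\in U_0$ let $\varrho(y)$ be the distance from $y$ to the point of the same level on the other side of $z_0$. We may assume that $U_0$ is invariant under this involution, and that $|da/d\varrho|\le1$.

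By (5.1) and the Morse lemma, for $q<q'$, $y\in M_q\cap U_0$ and $y'\in M_{q'}\cap U_0$,
$$\begin{aligned}\varrho(y')&\le\varrho(y)+Cq^{-2}&&\text{if $z_0$ is a minimum},\\ \varrho(y')&\ge\varrho(y)-Cq^{-2}&&\text{if $z_0$ is a maximum}.\end{aligned}\tag{B.1}$$
Here $C$ depends only on $h_0$.

Divide the range into blocks $B$ of $3N_0$ consecutive integers. Let $q_B$ be the first element of $B$ and $M_B=\bigcup_{q\in B}M_q$. Call $B$ *slow* if $a(M_B)$ and $\varrho(M_B\cap U_0)$ both have diameter at most $\eta'/q_B$. By (5.1) and (B.1),
$$\sum_{B\text{ not slow}}1/q_B=O(1).\tag{B.2}$$
In particular there is a slow block with $q_B=O(P)$.

In a slow block, the points of $M_B$ in each $U_z$ lie within $\eta/(8q_B)$ of one point, or of one of two points in the case of $U_0$. By (A), each third of $B$ contains an index $q$ for which

- $\|q(y-x_0)\|>\eta$ for all $y\in M_B$;
- $\|q(y-y')\|>\eta$ for all $y,y'\in M_B$ in different intervals.

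Call such indices *good*.

For good $q$ choose a maximizer $y_q$ of $\psi+f_q$. By (ii) it has a partner. The partner lies in the same interval, at distance $k/q+O(q^{-2})$ for some integer $k\ge1$. Since the block is slow, this forces $c$ to be critical, and the two points to lie in $U_0$ on opposite sides of $z_0$. Their distance lies between their two values of $\varrho$. Thus:

> (B.3) For good $q$, the number $k/q$ lies between two values of $\varrho$ on $M_q\cap U_0$, up to $O(q^{-2})$.

For two good indices of one slow block, the integers $k$ differ by at most $\eta'+3N_0|U_0|+o(1)<1$. So $k=k(B)$ depends only on the block.

**Step 3: $z_0$ is not a maximum.** Take good indices $q<q'$ in the first and last thirds of a slow block. At a maximum, (B.1) and (B.3) give $k/q'\ge k/q-Cq^{-2}$. So $q'-q$ is bounded by a constant depending only on $h_0$. This is false if $N_0$ was chosen large enough.

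**Step 4: a stretch with constant $k$.** Now $z_0$ is a minimum. Consider two consecutive slow blocks, with good indices $q<q'$ and integers $k,k'$. Suppose that $b$ other blocks lie between them. By (B.2), $q'/q$ is bounded.

Each of those $b$ blocks forces a drop of at least $\eta'/q'-O(q^{-2})$ in $a$ or in $\varrho$. By (5.1), (B.1) and (B.3),
$$k/q-k'/q'\ge b\eta'/(4q')-O(q^{-2}).$$
Hence
$$k'-k\le3(b+2)N_0\,(k/q)-b\eta'/4+o(1).$$
Since $N_0k/q\le\eta'/100+o(1)$, we get $k'\le k$, and $k'<k$ if $b\ge1$. In particular $k=O(P)$ throughout.

Start from a slow block near $P^{100}$, with first element $q_1$ and integer $k$. If some block meeting $[q_1,q_1(1+1/k)]$ is not slow or has a different integer, move to the next slow block beyond this interval. Each move lowers $k$, so the process stops.

By (B.2) and the bound $\prod_{k\le CP}(1+1/k)=O(P)$, it stops before $P^{102}$. We obtain a stretch $[q_1,q_1(1+1/k)]$ on which all blocks are slow and have the same $k$. Moreover $k\le q_1^{1/50}$.

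**Step 5: the contradiction.** Subtract constants from the $f_q$ so that $f_q(z_0)=0$. Write
$$\mathcal Y(y)=a(y)-a(z_0)=a_2(y-z_0)^2+O(|y-z_0|^3),\qquad\Gamma=a_2k^2/4,\qquad\sigma_p=p^{-2}.$$
For indices $p,p'$ in the stretch,
$$(f_p-f_{p'})(y)=(\sigma_p-\sigma_{p'})\big(\mathcal Y(y)+O(p^{-2}|y-z_0|)\big).\tag{B.4}$$

Good indices in the stretch have bounded gaps. Apply (B.1) and (B.3) to the good indices just before and after a good $p$. Away from the ends of the stretch this gives
$$|y_p-z_0|=\frac k{2p}\big(1+O(k/p)\big),\qquad \mathcal Y(y_p)=\Gamma\sigma_p\big(1+O(k/p)\big).$$
The difference $m(p)-m(p')$ lies between $(f_p-f_{p'})(y_{p'})$ and $(f_p-f_{p'})(y_p)$. Summing over consecutive good indices, we get
$$m(p)-m(p')=\tfrac12\Gamma(\sigma_p^2-\sigma_{p'}^2)+O(\Gamma\sigma_p^2/p)\tag{B.5}$$
for all good $p,p'$ away from the ends.

Let $q'$ be a good index nearest the middle of the stretch. Put $x=y_{q'}$ and $e=1/(10k)$. By (A), choose $q=q'(1-e)+O(1)$ such that
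$$\|q(x-z)\|>2\eta\qquad\text{for all }z\in Z_c\setminus\{z_0\}.$$
By (ii), $x$ has a partner $y$ for this $q$. Write
$$\sigma=\sigma_q,\qquad\sigma_{q'}=\sigma(1+w_0),\qquad w_1=(1+e)^2-1,\qquad\mathcal Y(y)=\Gamma\sigma(1+\zeta).$$
Then $w_0=(1-e)^2-1+O(1/q)$.

We claim that $|\zeta|\ge w_1-O(k/q)$.

- If $y\in U_0$, then $2q|y-z_0|=|k-\tfrac1{10}+2j|+O(k^2/q)$ for some $j\ne0$. The right side is at least $k+\frac1{10}$ or at most $k-\frac{19}{10}$, up to the error term. This gives the claim.
- If $y\notin U_0$, its distance from $a^{-1}(c)$ is at least $\eta/q$. So $|\mathcal Y(y)|$ is at least a fixed multiple of $1/q$, and $|\zeta|$ is large.

In both cases the bound on $|\zeta|$ persists when the error term of (B.4) is absorbed into $\zeta$.

Choose a good index $p$ with $\sigma_p=\sigma(1+w)$, where $w=w_1\operatorname{sign}\zeta+O(1/q)$. Such an index exists well inside the stretch. We have $\psi(x)+f_{q'}(x)=m(q')$ and $\psi(y)+f_p(y)\le m(p)$. By (B.4) and (B.5),
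$$\begin{aligned}(\psi+f_q)(x)-(\psi+f_q)(y)&\ge m(q')-m(p)+(f_q-f_{q'})(x)-(f_q-f_p)(y)\\&=\Gamma\sigma^2\big(w\zeta-\tfrac12w^2-\tfrac12w_0^2+O(1/q)\big)\\&\ge\Gamma\sigma^2\big(\tfrac12(w_1^2-w_0^2)-O(1/q)\big)\\&=\Gamma\sigma^2\big(4e^3-O(1/q)\big).\end{aligned}$$
Since $k\le q^{1/50}$, the last expression is at least a fixed multiple of $q^{-4}/k$. This exceeds $q^{-7}$ and contradicts (ii). ∎
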